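\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}

\title[Self-intersection of vortex sheets]{Self-intersection of vortex sheets\\ with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interface between two planar ideal fluids with surface tension can self-intersect in finite time, for every ratio of the densities. This answers a question left open by Fefferman, Ionescu and Lie \cite{FIL}. The initial data have any prescribed finite number of derivatives. The curvature stays bounded in $C^{1,\alpha}$ up to the collision, with $\alpha<1$ arbitrary, so the $C^{1,1}$ bound assumed in the no-splash theorem of Coutand and Shkoller \cite{CS} is optimal on the H\"older scale. In the second part we show by the same construction that a gravity-capillary wave can reach a flat bottom in finite time.
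\end{abstract}

\maketitle

\section{Introduction}

We study two incompressible, inviscid and irrotational fluids in the plane. They occupy domains $\Omega_-(t)$ and $\Omega_+(t)$ separated by a vortex sheet $\Gamma(t)$ with surface tension, and they obey
\begin{equation}\label{euler}
\begin{cases}
\rho_\pm(\dt u_\pm+u_\pm\cdot\nabla u_\pm)+\nabla p_\pm=0&\text{in }\Omega_\pm(t),\\
\operatorname{div}u_\pm=\operatorname{curl}u_\pm=0&\text{in }\Omega_\pm(t),\\
u_-\cdot \mathbf n=u_+\cdot \mathbf n=V,\qquad p_--p_+=\kappa&\text{on }\Gamma(t).
\end{cases}
\end{equation}
Here $\mathbf n$ is the outer normal of $\Omega_-$, $V$ is the normal speed of $\Gamma$, and $\kappa$ is its curvature, positive when $\Omega_-$ is convex. The surface tension coefficient is normalized to $1$. The densities satisfy $\rho_->0$ and $\rho_+\geq0$. The case $\rho_+=\rho_-$ is the Kelvin--Helmholtz problem, and $\rho_+=0$ is the case of a liquid in vacuum. Local well-posedness in Sobolev spaces was proved, in various geometries, by Ambrose \cite{Am}, by Cheng, Coutand and Shkoller \cite{CCS} and by Shatah and Zeng \cite{SZ}.

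The computations of Hou, Lowengrub and Shelley \cite{HLS} indicate that two arcs of the sheet can collide, expelling the fluid between them. Related computations are due to Pugh and Shelley \cite{PS} for thin jets and to Burton and Taborek \cite{BT}. Collisions through a \emph{vacuum} region, called splashes, were constructed by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG1,CCFGG2}. For collisions through a \emph{fluid}, the main theorems are negative. Fefferman, Ionescu and Lie \cite{FIL} excluded them as long as the interface is bounded in $C^4$ and the velocity of one fluid is bounded in $C^3$. Coutand and Shkoller \cite{CS} excluded them under the hypothesis
\begin{equation}\label{CS}
\sup_t\big(\|u_+\|_{W^{2,\infty}(\Gamma(t))}+\|\kappa\|_{W^{2,\infty}(\Gamma(t))}\big)<\infty .
\end{equation}
Whether the sheet can self-intersect at all was left open in \cite[Remark 1.2(iii)]{FIL}; see also \cite[\S1]{CS} and the survey \cite{IP}. As a step towards this problem, C\'ordoba, Enciso and Grubic \cite{CEG} constructed \emph{stationary} self-intersecting interfaces when the squeezed fluid has small density. Coutand \cite{Co} proved finite time breakdown for a heavy drop in a container, by an argument that does not produce a self-intersection. For self-similar solutions of the one-fluid capillary problem we refer to \cite{CCGGP}.

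Our purpose is to construct solutions of \eqref{euler} in which such a collision forms dynamically. We do so in the two geometries described below.

\subsection{The closed sheet}
We call \emph{pinched curve} a smooth regular closed curve $z_*=(x_*,y_*):\R/4\pi\Z\to\R^2$ with the following properties. The function $x_*$ is odd, $y_*$ is even, and $z_*(\sigma+2\pi)=-z_*(\sigma)$. The only self-intersection is $z_*(0)=z_*(2\pi)=0$. Finally, for some small $\sigma_0>0$,
\begin{equation}\label{circle}
z_*(\sigma)=(\sigma,h_*(\sigma)),\qquad h_*(\sigma)=\tfrac12-\sqrt{\tfrac14-\sigma^2},\qquad|\sigma|\leq2\sigma_0 .
\end{equation}
Thus $z_*$ bounds a dumbbell, symmetric in both axes, whose neck is closed by two tangent circular arcs. As \eqref{euler} is reversible, we place the collision at $t=0$ and work with $t>0$.

\begin{theorem}\label{thm:main}
Let $\rho_->0$, $\rho_+\geq0$, and let $z_*$ be a pinched curve. Let $s\geq4$ be an integer, $\alpha\in(0,1)$ and $\delta>0$. For every sufficiently large even integer $N$ there exist $t_0,c>0$ and a finite energy solution of \eqref{euler} on $(0,t_0]$ with the following properties.
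\begin{enumerate}
\item[(i)] For $t>0$, $\Gamma(t)$ is a simple closed curve enclosing $\Omega_-(t)$. It has a regular parametrization $z\in C^s((0,t_0]\times\R/4\pi\Z)$.
\item[(ii)] In a fixed neighborhood of the origin $\Omega_-(t)=\{|y|<h(t,x)\}$, where
$$\tfrac14(ct^N+x^2)\leq h(t,x)\leq4(ct^N+x^2),\qquad h(t,0)=ct^N(1+O(t^2)).$$
\item[(iii)] As $t\to0$, $z(t)$ converges in $C^3$ to a regular curve $z(0)$ which self-intersects at the origin and nowhere else, and $\|z(0)-z_*\|_{C^2}\leq\delta$.
\item[(iv)] We have
$$\sup_{0<t\leq t_0}\big(\|z(t)\|_{C^{3,\alpha}}+\|u_+(t,z(t))\|_{C^{2,\alpha}}+\|u_-(t,z(t))\|_{C^\alpha}\big)<\infty .$$
\end{enumerate}
\end{theorem}

Changing $(t,u_\pm)$ into $(t_0-t,-u_\pm)$ gives the following.

\begin{corollary}
For all $\rho_->0$, $\rho_+\geq0$, $s\geq4$ and $\alpha\in(0,1)$, there is a solution of \eqref{euler} which starts from a simple closed curve of class $C^s$ and self-intersects in finite time. Up to that time $u_+$ is bounded in $C^{2,\alpha}(\Gamma(t))$ and $\kappa$ is bounded in $C^{1,\alpha}(\Gamma(t))$. In particular, the norm of $\kappa$ in \eqref{CS} cannot be replaced by a $C^{1,\alpha}$ norm.
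\end{corollary}

For $\rho_+=0$ this is the pinch-off of a planar ideal drop into two drops.

\begin{remark}
The sheet strength stays bounded, by (iv). Such a bound is not an obstruction by itself: in a film of half-width $\lambda(t)+x^2$ the mean velocity is $-\lambda'x/(\lambda+x^2)$, which is bounded whenever $|\lambda'|\leq C\sqrt\lambda$. What blows up is the strain $h_t/h\sim N/t$ at the neck.
\end{remark}

\begin{remark}
The exponent $N$ depends on $s$, and we do not obtain $C^\infty$ data. We also make no stability claim. Our collisions are much softer than those seen in \cite{HLS,PS,BT}.
\end{remark}

The strategy is the one used by Banica, Faou and Miot \cite{BFM} for almost parallel vortex filaments. One starts at the collision time, from a profile in which a large parameter makes the singular interaction weak. One then adds a remainder which vanishes at $t=0$ and is pointwise smaller than the distance between the colliding curves. Here that distance is of order $t^N+x^2$, and the large parameter is $N$.

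Two things have to be done differently. First, our profile is not self-similar. It is a polynomial in $t$, and a Fredholm argument allows us to open the gap exactly at order $t^N$. Second, the problem is quasilinear, and the energy estimates lose powers of the gap. We therefore improve the profile beforehand, using the linearized equation around a \emph{closed} neck. Each correction costs five time derivatives and gains a factor $t^{N/5}$. The use of high order approximate solutions of finite smoothness is in the spirit of \cite{KST}, and the compactness argument from the singular time goes back to \cite{Me}. Potential flows in cusps were studied earlier in \cite{MR,CEG}.

\subsection{The case of a layer over a flat bottom}
Let now
$$\Omega_-(t)=\{0<y<h(t,x)\},\qquad\Omega_+(t)=\{y>h(t,x)\},\qquad x\in\R/2\pi\Z .$$
The bottom $y=0$ is impermeable, and we add a gravity force $-\rho_\pm\mathsf g\,e_y$ to \eqref{euler}. For $\rho_+=0$ this is the gravity-capillary water wave system. For $\mathsf g=0$, reflection in the bottom gives the planar jet of \cite{PS}. Geng and Granero-Belinch\'on \cite{GG} showed that the depth cannot vanish while the interface and the velocity remain sufficiently smooth. Without this proviso it can.

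\begin{theorem}\label{thm:layer}
Let $\rho_->0$, $\rho_+\geq0$ and $\mathsf g\in\R$. Let $h_*$ be smooth, even, $2\pi$-periodic, positive outside $2\pi\Z$, and given by \eqref{circle} near $0$. Let $s,\alpha,\delta$ be as above. For every sufficiently large even $N$ there exist $t_0,c>0$ and a finite energy solution with $0<h\in C^s((0,t_0]\times\R/2\pi\Z)$ which satisfies the estimates in (ii) and (iv), with $z=(x,h)$. As $t\to0$, $h(t)$ converges in $C^3$ to a function which vanishes exactly at $x=0$ and is $\delta$-close to $h_*$ in $C^2$.
\end{theorem}

Theorem \ref{thm:main} is proved in \S\ref{sec:main}, using three technical lemmas. In \S\ref{sec:layer} we give the changes needed for Theorem \ref{thm:layer}. The three lemmas are proved in \S\ref{sec:est}.

\medskip

\textbf{Notation.} We write $(a,b)^\perp=(-b,a)$. Unknowns and test functions of $\sigma$ are even and $2\pi$-periodic, and $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(-\pi,\pi)$. A subscript $\sharp$ on a space indicates zero mean, and $\Pi$ subtracts the mean. We denote by $\Pi_M$ the orthogonal projection onto the span of $\cos\sigma,\dots,\cos M\sigma$. For odd $f$, $\partial^{-1}f$ is its even primitive on $0<|\sigma|\leq\pi$ with zero mean. By Hardy's inequality,
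\begin{equation}\label{hardy}
\|\partial^{-1}f\|_{L^2}\leq C\|\sigma f\|_{L^2}.
\end{equation}
All constants may depend on $z_*$ and $\rho_\pm$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The framework}
Take a smooth transversal vector field along $z_*$ which respects the two symmetries and equals $(0,1)$ for $|\sigma|\leq2\sigma_0$. Reparametrizing the segments that it spans, we get a smooth map $\Phi(\sigma,\tau)$, defined for small $|\tau|$, such that
$$\Phi(\sigma,0)=z_*(\sigma),\qquad\det(\Phi_\sigma,\Phi_\tau)=1,$$
and $\Phi=(\sigma,h_*(\sigma)+\tau)$ for $|\sigma|\leq2\sigma_0$. We look for the interface in the form
$$z(t,\sigma)=\Phi(\sigma,\eta(t,\sigma)),$$
where $\eta$ has constant mean. Then $z_t\cdot z_\sigma^\perp=\eta_t$, and the half-width of the neck is $h=h_*+\eta$.

Given $\eta$ and $g\in H^1_\sharp$, let $Q(\sigma)=\int_0^\sigma g$. Let $\Psi_\pm$ be the bounded harmonic functions in $\Omega_\pm$ with $\Psi_\pm(z)=Q$. They are odd in $x$ and in $y$. The fields $u_\pm=\nabla^\perp\Psi_\pm$ have finite energy and satisfy $u_\pm\cdot z_\sigma^\perp=g$. We set
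$$U_\pm(\eta)g=u_\pm(z)\cdot z_\sigma,\qquad K(\eta)=\partial^{-1}\big(\rho_-U_-(\eta)-\rho_+U_+(\eta)\big).$$
The functions $U_\pm g$ are odd, so $u_\pm$ have single-valued potentials. For $g=\eta_t$, the quantity $\frac12|u_\pm|^2-u_\pm\cdot z_t$ equals
$$B_\pm(\eta)[g,g]=\frac{(U_\pm g)^2-g^2-2(\Phi_\tau\cdot z_\sigma)\,g\,U_\pm g}{2|z_\sigma|^2}.$$
By Bernoulli's law, $-p_\pm=\rho_\pm(\dt\partial^{-1}U_\pm\eta_t+B_\pm)$ on the interface, up to functions of $t$. Hence we obtain a solution of \eqref{euler} as soon as
\begin{equation}\label{eq}
\E(\eta):=\dt\big(K(\eta)\eta_t\big)+\Pi\big((\rho_-B_--\rho_+B_+)(\eta)[\eta_t,\eta_t]+\kappa(\eta)\big)=0 .
\end{equation}
Here $\kappa(\eta)=-|z_\sigma|^{-3}\eta_{\sigma\sigma}+b(\sigma,\eta,\eta_\sigma)$ with $b$ smooth. We write $D$ for the derivative with respect to $\eta$, and $L_\eta=D\E(\eta)$.

We shall use the classical variational structure of \eqref{eq}. By Green's formula,
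$$K(\eta)[g,\tilde g]:=\langle K(\eta)g,\tilde g\rangle=\frac12\sum_\pm\rho_\pm\int_{\Omega_\pm}\nabla\Psi_\pm\cdot\nabla\tilde\Psi_\pm .$$
When $\eta$ varies in the direction $v$ with $g$ fixed, the variation of $\Psi_\pm$ on the boundary is $-v\,\Phi_\tau\cdot\nabla\Psi_\pm$. This gives Hadamard's formula
\begin{equation}\label{hadamard}
-\tfrac12DK(\eta)[v][g,g]=\big\langle(\rho_-B_--\rho_+B_+)(\eta)[g,g],v\big\rangle .
\end{equation}
So, with $\V(\eta)=\int_{-\pi}^\pi|z_\sigma|\,d\sigma$ and for $v=v(\sigma)$ of zero mean,
\begin{equation}\label{weak}
\langle\E(\eta),v\rangle=\frac d{dt}K(\eta)[\eta_t,v]-\frac12DK(\eta)[v][\eta_t,\eta_t]+D\V(\eta)[v].
\end{equation}

For $\mu\geq0$ and $0\leq p\leq2$ we set
$$\ell=(\sigma^2+\mu)^{1/2},\qquad\|w\|_{[p]}=\|w\|_{H^2}+\|\ell^{-p}w\|_{L^\infty(-\pi,\pi)},$$
and $|g|_\eta=K(\eta)[g,g]^{1/2}$. We say that $\eta$ is \emph{$\mu$-admissible} if
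$$\|\eta\|_{H^2}<\delta_0,\qquad\tfrac14\ell^2\leq h_*+\eta\leq4\ell^2\quad\text{for }|\sigma|\leq\sigma_0 .$$
This is a convex condition on $(\eta,\mu)$. The constant $\delta_0$ is small and depends only on $z_*$. The curve is then simple if $\mu>0$, and it self-intersects only at the origin if $\mu=0$.

In $D^mK(\eta)[w_1,\dots,w_m][g,\tilde g]$ we call the $w_i$ \emph{shape arguments} and $g,\tilde g$ \emph{velocity arguments}. Only the latter must have zero mean.

\begin{lemma}\label{static}
Let $\eta$ be $\mu$-admissible with $\mu>0$. Then $U_\pm$ and $K$ are smooth near $\eta$ in $H^2$, and the following estimates hold with constants independent of $\eta$ and $\mu$.

\textup{(a)} For $p_0,\dots,p_m\in[0,2]$ we have, pointwise,
$$|D^mU_-(\eta)[w_1,\dots,w_m]g|\leq C\ell^{p_0-1}\|g\|_{[p_0]}\prod_{i=1}^m\ell^{p_i-2}\|w_i\|_{[p_i]} .$$
If $p_0=0$, the norm of $g$ may be replaced by $\|g\|_{H^1}$. For $U_+$ the bound is $C\|g\|_{H^1}\prod\|w_i\|_{H^2}$.

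\textup{(b)} $C^{-1}\|g\|_{H^{-1}}\leq|g|_\eta\leq C\|g\|_{L^2}$.

\textup{(c)} We have
$$|D^mK(\eta)[w_1,\dots,w_m][g,\tilde g]|\leq C\|g\|_{[9/5]}\|\tilde g\|_{[9/5]}\prod\|w_i\|_{[2]} .$$
Any two of these norms may be replaced by \emph{weak norms}, namely $\|\cdot\|_{H^1}$ for a shape argument and $|\cdot|_\eta$ for a velocity argument.

\textup{(d)} We have
$$|D^{m+1}K(\eta)[v,w_1,\dots,w_m][g,\tilde g]|\leq C\|v\|_{L^2}\|g\|_{[9/5]}\|\tilde g\|_{[9/5]}\prod\|w_i\|_{[2]} .$$
One may replace either $\|g\|_{[9/5]}$ by $\|g\|_{H^1}$, or one $\|w_i\|_{[2]}$ by $\|w_i\|_{H^2}$.

\textup{(e)} Let $U=U_\pm(\eta)g$. Then $\|U\|_{C^{1/4}}\leq C\|g\|_{[9/5]}$. If $\vartheta>0$, $0<\beta\leq1-2\vartheta$ and $\|\eta\|_{C^{2,\beta}}+\|g\|_{C^2}+\|g\|_{[2-\vartheta]}\leq R$, then
$$\|U\|_{C^{1-\vartheta}}+\|U^2\|_{C^{1,\beta}}+\|gU\|_{C^{1,\beta}}\leq C(R,\beta,\vartheta).$$
\end{lemma}

Apply (a) with two exponents equal to $0$ and the others equal to $2$. The resulting derivatives of $U_\pm$ are $O(\ell^{-3})$, and those of $B_\pm$ are $O(\ell^{-2})$. Moreover $\kappa:H^2\to L^2$ is smooth, and $\|\sigma\ell^{-3}\|_{L^2}+\|\ell^{-2}\|_{L^2}\leq C\mu^{-3/4}$. By \eqref{hardy}, at any time when $\eta$ is $\mu$-admissible,
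\begin{equation}\label{second}
\|\dt^jD^2\E(\eta)[w,\tilde w]\|_{L^2}\leq C\mu^{-\frac34}\sum\|\dt^iw\|_{H^2}\|\dt^{i'}\tilde w\|_{H^2}\prod_l\|\dt^{i_l}\eta\|_{[2]} .
\end{equation}
The sum is over $i+i'+\sum i_l\leq j+2$ with $i_l\geq1$, and the product may be empty. It will be essential that $3/4<1$.

We extend the definitions to closed necks by a limit. If $\eta$ is $0$-admissible, then $\eta+\eps$ is $\eps$-admissible for small $\eps>0$. By (a) with an additional shape argument equal to $1$, the functions $D^mU_\pm(\eta+\eps)[w_1,\dots,w_m]g$ converge as $\eps\to0$, locally uniformly in $\sigma\neq0$. These limits define $D^mU_\pm(\eta)$, and hence $K(\eta)$, $\E(\eta)$ and $L_\eta$. The bounds (a) and (b) persist. So does Taylor's formula, which shows that these objects depend smoothly on $\eta$ for the norm $\|\cdot\|_{[2]}$. For $m=0$, the limit is still given by the bounded solutions of the Dirichlet problems, since these are unique.

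Let $\cD=\{w\in C^\infty_\sharp:\ w(0)=0\}$.

\begin{lemma}\label{cusp}
\textup{(a)} If $w_1,\dots,w_m,g\in\cD$, then $D^mU_\pm(0)[w_1,\dots,w_m]g$ is smooth.

\textup{(b)} $K(0)$ maps $\cD$ onto $C^\infty_\sharp$.
\end{lemma}

The third lemma is an energy estimate for Galerkin approximations.

\begin{lemma}\label{energy}
For each integer $k\geq8$ there are $\eps_k,C_k>0$ with the following property. Let $0<t_1<t_0\leq1$, and let $\nu\geq1$ be a nonincreasing $C^1$ function on $[t_1,t_0]$. Let $\bar\eta\in C^{k+2}([t_1,t_0],H^2)$ have constant mean, be $\mu(t)$-admissible with $\mu(t)>0$, and satisfy
\begin{equation}\label{hyp}
\|\dt^j\bar\eta\|_{[2]}\leq\nu^j,\qquad\|\dt^j\bar\eta\|_{[9/5]}\leq\eps_k\nu^{j-1},\qquad1\leq j\leq k+2 .
\end{equation}
Let $f\in C^{k+1}([t_1,t_0],L^2)$ and $r=\Pi_Mr\in C^{k+2}$ vanish near $t_1$. Assume either that $\Pi_M(L_{\bar\eta}r-f)=0$, or that
\begin{equation}\label{galerkin}
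\Pi_M\big(\E(\bar\eta+r)-\E(\bar\eta)-f\big)=0 .
\end{equation}
In the second case assume also that $\bar\eta+r$ is $\mu(t)$-admissible and that $\|\dt^jr\|_{[2]}\leq\eps_k$ for $j\leq k-1$. Then, for $j\leq k-1$,
$$\|\dt^jr(t)\|_{H^2}^2\leq C_k\nu(t)^{2j}\int_{t_1}^t\exp\Big(C_k\int_{t'}^t\nu\Big)\|\dt^{k+1}f(t')\|_{L^2}^2\,dt' .$$
\end{lemma}

The proofs of these three lemmas occupy \S\ref{sec:est}.

\subsection{The collision profile}
Let $N=2n\geq8$. The profile is $\eta^0+W$, where
$$\eta^0=\sum_{j=0}^{n-2}t^{2j}a_j,\qquad W=\sum_{j=n-1}^Nt^{2j}a_j .$$
We take $a_j\in X_j$, where
$$X_j=\begin{cases}\{a\in C^2_\sharp:\ a(0)=0\}&\text{if }j\leq n-2,\\ \{a\in H^2_\sharp:\ a(0)=0\}&\text{if }j=n-1,\\ H^2_\sharp&\text{if }j\geq n.\end{cases}$$
For small $a_0$ and $t$, the function $\eta^0(t)$ is $0$-admissible. Note that for even functions
\begin{equation}\label{even}
|a(\sigma)-a(0)|\leq C|\sigma|^{3/2}\|a\|_{H^2},\qquad|a(\sigma)-a(0)|\leq\sigma^2\|a\|_{C^2}.
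\end{equation}

\begin{lemma}\label{profile}
One can choose $a_j\in X_j$, with $\|a_0\|_{C^2}$ arbitrarily small and $c:=a_n(0)>0$, so that $\E(\eta^0)+L_{\eta^0}W$ is a smooth $L^2$-valued function of $t$ which is $O(t^{2N})$.
\end{lemma}

\begin{proof}
By Lemma \ref{static}(a) and \eqref{hardy}, this function is smooth for small $t$. It is even in $t$. Its Taylor coefficient of order $2j$ has the form
\begin{equation}\label{Fj}
F_j=(2j+2)(2j+1)K(a_0)a_{j+1}+G_j(a_0,\dots,a_j),\qquad0\leq j\leq N-1 .
\end{equation}
Let $Y_j=C^0_\sharp$ for $j\leq n-2$, let $Y_j=L^2_\sharp$ otherwise, and let $Y=\prod Y_j$. We claim that $F=(F_j)$ is a smooth map into $Y$ for small $a_0$. Each term of $F_j$ contains at most one $a_i$ with $i\geq n-1$. So the terms coming from $U_\pm$ are $O(1/|\sigma|)$, those coming from $B_\pm$ are bounded, and $F_j\in L^2$. For $j\leq n-2$, the only term with such an $a_i$ is $K(a_0)a_{n-1}$, which is Lipschitz by \eqref{even} and Lemma \ref{static}(a) with $p_0=3/2$. The other terms are continuous. The same bounds hold for all derivatives in $a_0$, which proves the claim.

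Start from $a_0^*=0$. By Lemma \ref{cusp} we can solve $F_0=0$, $F_1=0,\dots$ successively, with $a^*_{j}\in\cD$. This zero $a^*$ of $F$ has $a_n^*(0)=0$, so the neck stays closed. To open it, we show that the derivative at $a^*$ of
$$\mathbf F(a)=(F(a),a_n(0))\in Y\times\R$$
is onto.

Consider the square matrix $(\partial F_j/\partial a_i)_{0\leq i,j\leq N-1}$ at $a^*$. Above the diagonal, its only nonzero entries are multiples of $K(0):X_{j+1}\to Y_j$. Its diagonal entries send $w$ to $\Pi D\kappa(0)w$ plus a linear combination of
$$DK(0)[w]a_1^*,\qquad DK(0)[a_1^*]w,\qquad\Pi B_\pm(0)[a_1^*,w].$$
By Lemma \ref{static}(a), the first two of these operators and $K(0)$ send bounded sets to functions whose derivatives are $O(1)$ if $j\leq n-2$, and $O(1/|\sigma|)$ otherwise. They are therefore compact into $Y_j$. The third is bounded from $H^1$ to $L^\infty$, so it is compact on $X_j$. Finally $\Pi D\kappa(0):X_j\to Y_j$ is Fredholm, because $D\kappa(0)$ is a nondegenerate second order differential operator. Modulo compact operators, the matrix is thus triangular with Fredholm diagonal, so it is Fredholm. It follows that the range of $D\mathbf F(a^*)$ has finite codimension and is closed.

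By \eqref{Fj} and Lemma \ref{cusp}, for smooth $y\in Y$ the system $DF(a^*)w=y$ can be solved successively with $w_0=0$ and $w_j\in\cD$. Hence the range contains a dense subset of $Y\times\{0\}$, and so all of $Y\times\{0\}$. It also contains an element whose last component is $1$. Therefore $D\mathbf F(a^*)$ is onto.

A $C^1$ map between Banach spaces whose derivative at a point is onto sends neighborhoods of that point to neighborhoods of its image \cite{Gr}. So $\mathbf F(a)=(0,c)$ has a solution as close to $a^*$ as we wish, if $c>0$ is small.
\end{proof}

We fix such a profile, with $\|a_0\|_{C^2}\leq1/4$ and $\|a_0\|_{H^2}\leq\delta_0/2$, and we set
$$\lambda(t)=ct^N .$$
Until the end of this section, $C$ may depend on $N$ and on the profile, and $t_0$ will be decreased finitely many times. The norms $\|\cdot\|_{[p]}$ refer to $\mu=\lambda(t)$ unless stated otherwise. For a space $X$, let $\cO^\gamma_q(X)$ be the set of $w\in C^q((0,t_0],X_\sharp)$ such that
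$$\|\dt^jw(t)\|_X\leq Ct^{\gamma N},\qquad0\leq j\leq q .$$

\begin{lemma}\label{gain}
Let $9\leq q\leq N/20-2$, $\gamma>0$ and $w\in W+\cO_q^{11/10}(H^2)$. Set $\eta=\eta^0+w$. If $t_0$ is small, the following hold.

\textup{(a)} $\eta(t)$ is $\lambda(t)$-admissible, and for $0\leq j\leq q$
\begin{equation}\label{shape}
\|\dt^jw\|_{H^2}\leq Ct^{N-2-j},\qquad\|\dt^j(\eta-a_0-\lambda)\|_{[2]}\leq Ct^{2-j}.
\end{equation}
For $1\leq j\leq q$,
\begin{equation}\label{rates}
\|\dt^j\eta\|_{[2]}\leq(2N/t)^j,\qquad\|\dt^j\eta\|_{[2-3j/N]}\leq C,\qquad\|\eta_t\|_{[9/5]}\leq Ct .
\end{equation}

\textup{(b)} $L_\eta-L_{\eta^0}$ maps $\cO_q^\gamma(H^2)$ into $\cO_{q-2}^{\gamma+1/5}(L^2)$. Moreover $\E(\eta^0+W)\in\cO_{q-2}^{11/10}(L^2)$.

\textup{(c)} For $f\in\cO_q^\gamma(L^2)$ there is $\omega\in\cO_{q-3}^\gamma(H^2)$ with $L_{\eta^0}\omega=f$.
\end{lemma}

\begin{proof}
(a) The first bound in \eqref{shape} is clear. For the second, write
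$$\eta-a_0-\lambda=(\eta^0-a_0)+t^{N-2}a_{n-1}+t^N(a_n-c)+\sum_{j>n}t^{2j}a_j+(w-W).$$
For the first three terms use \eqref{even} and $|\sigma|^{3/2}\leq\lambda^{-1/4}\ell^2$. For the last two use $\ell^2\geq\lambda$. Admissibility follows, since $\sigma^2\leq h_*\leq2\sigma^2$, and so does the first bound in \eqref{rates}. The two other bounds are obvious for $\eta^0$. For $w$ they follow from
$$|\dt^jw|\leq Ct^{-j}\min(\ell^2,t^{N-2})\leq Ct^{-j+\theta(N-2)}\ell^{2-2\theta},$$
with $\theta=3j/(2N)$ and $\theta=1/10$ respectively.

(b) Let $0<\theta\leq1$ and let $\eps>0$ be small. The function $\eta^0+\theta w+\eps$ is $\mu$-admissible with $\mu=\theta\lambda+\eps$. For this $\mu$ its time derivative of order $j\geq1$ is $O(t^{-j})$ in $\|\cdot\|_{[2]}$, because
$$|\dt^j(\eta^0+\theta w)|\leq C\sigma^2+C\theta t^{-j}(\sigma^2+\lambda).$$
We apply \eqref{second}, integrate in $\theta$, and let $\eps\to0$. For $\omega\in\cO^\gamma_q(H^2)$, $j\leq q-2$ and $\theta\leq1$ this gives
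$$\|\dt^j(L_{\eta^0+\theta w}-L_{\eta^0})\omega\|_{L^2}\leq Ct^{N-2-q}\,t^{\gamma N}\int_0^1(\theta'\lambda)^{-3/4}d\theta'\leq Ct^{(\gamma+1/5)N}.$$
This proves the first claim. Since $W\in\cO_q^{9/10}(H^2)$, the second follows from Lemma \ref{profile} and the identity
$$\E(\eta^0+W)=\E(\eta^0)+L_{\eta^0}W+\int_0^1(L_{\eta^0+\theta W}-L_{\eta^0})W\,d\theta .$$

(c) Let $\varphi$ be smooth, with $\varphi=0$ on $[0,2]$ and $\varphi=1$ on $[3,\infty)$. Integrating from $t=0$, we see that $\|\dt^jf\|_{L^2}\leq Ct^{\gamma N+q-j}$. Hence
\begin{equation}\label{cutoff}
\|\dt^q(\varphi(t/t_1)f)\|_{L^2}\leq Ct^{\gamma N}\quad\text{uniformly in }t_1 .
\end{equation}
The background $\bar\eta=\eta^0+\eps$ satisfies \eqref{hyp} with $k=q-1$, $\mu=\eps$ and a constant $\nu$ independent of $\eps$, provided $t_0$ is small. Since $K$ is positive, $\Pi_M(L_{\bar\eta}r-\varphi(t/t_1)f)=0$ is a regular linear system of ordinary differential equations. We solve it with zero data at $t_1$. Lemma \ref{energy} gives $\|\dt^jr\|_{H^2}\leq Ct^{\gamma N}$ for $j\leq q-2$, uniformly in $M,\eps,t_1$. By \eqref{second},
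$$\|(L_{\eta^0+\eps}-L_{\eta^0})r\|_{L^2}\leq C\eps^{1/4}\sum_{j\leq2}\|\dt^jr\|_{H^2}.$$
We obtain $\omega$ as a weak limit, letting first $M\to\infty$ and then $\eps,t_1\to0$.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}
We may assume that $\alpha\geq1/4$. We choose integers $k,I,q,N$, in this order, such that $N$ is even and
$$k\geq3s,\quad\frac2{k-3}\leq1-\alpha,\quad I\geq5(C_k+3),\quad q=k+3+5I,\quad N\geq20(q+2).$$
This is possible because the constant $C_k$ of Lemma \ref{energy} does not depend on $N$.

\medskip

\textbullet\ \textbf{Correction of the profile.}
We construct, for $0\leq i\leq I$, functions $w^i$ such that
$$w^i\in W+\cO^{11/10}_{q-5i}(H^2),\qquad\E(\eta^0+w^i)\in\cO^{11/10+i/5}_{q-5i-2}(L^2).$$
By Lemma \ref{gain}(b) we can take $w^0=W$. Given $w^i$, let $\omega$ be the solution of $L_{\eta^0}\omega=-\E(\eta^0+w^i)$ given by Lemma \ref{gain}(c), and set $w^{i+1}=w^i+\omega$. Then
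$$\E(\eta^0+w^{i+1})=\int_0^1(L_{\eta^0+w^i+\theta\omega}-L_{\eta^0})\omega\,d\theta,$$
and Lemma \ref{gain}(b), whose constants are uniform in $\theta$, closes the induction. The function $\bar\eta=\eta^0+w^I$ satisfies
$$\E(\bar\eta)\in\cO^\gamma_{k+1}(L^2),\qquad\gamma=C_k+3 .$$

\textbullet\ \textbf{The remainder.}
By \eqref{rates}, $\bar\eta$ satisfies \eqref{hyp} with $\mu=\lambda$ and $\nu=2N/t$ if $t_0$ is small. We solve the system of ordinary differential equations \eqref{galerkin} with $f=-\varphi(t/t_1)\E(\bar\eta)$ and zero data at $t_1$. As long as $r$ satisfies the hypotheses of Lemma \ref{energy}, that lemma and \eqref{cutoff} give
$$\|\dt^jr(t)\|_{H^2}^2\leq Ct^{-2j}\int_{t_1}^t(t/t')^{2NC_k}(t')^{2\gamma N}dt'\leq Ct^{4N},\qquad j\leq k-1 .$$
Hence $\|\dt^jr\|_{[2]}\leq Ct^N$, with $C$ independent of $M$ and $t_1$. For small $t_0$, this bound and \eqref{shape} show that those hypotheses hold with strict inequalities. By continuity, $r$ exists and obeys these bounds on all of $[t_1,t_0]$.

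Let $M\to\infty$ and $t_1\to0$. A subsequence converges in $C^2_{\rm loc}((0,t_0],C^1)$ to some $r\in\cO^2_{k-2}(H^2)$. By Lemma \ref{static}(c), the terms in \eqref{weak} pass to the limit. Thus $\eta=\bar\eta+r$ solves \eqref{eq}, and it satisfies \eqref{shape} and \eqref{rates} for $j\leq k-2$. In particular the curve is simple for $t>0$, (ii) holds, and $\eta(t)\to a_0$ in $H^2$.

\medskip

\textbullet\ \textbf{Regularity for $t>0$.}
We know that $\eta\in C^{k-2}_t(C^{1,1/4})$. Suppose that $\eta\in C_t^{j+2}(C^{m,1/4})$ with $m\geq1$. Classical Schauder theory gives $U_\pm(\eta)\eta_t\in C_t^{j+1}(C^{m-1,1/4})$. By \eqref{eq}, $\kappa\in C_t^j(C^{m-1,1/4})$, and so $\eta\in C_t^j(C^{m+1,1/4})$. After $s-1$ steps we reach $\eta\in C_t^{k-2s}(C^s)$. This proves (i), and the solution is classical.

\medskip

\textbullet\ \textbf{Bounds up to the collision.}
In this step all bounds are uniform on $(0,t_0]$. Let $U=U_\pm(\eta)\eta_t$ and $\vartheta=3/N$. Lemma \ref{static}(a) and the second bound in \eqref{rates} show that $\dt^jU$ is bounded in $L^\infty$ for $j\leq k-3$, since $(j+1)\vartheta<1$. By \eqref{eq} and its time derivative, $\eta$ and $\eta_t$ are then bounded in $C^2$. By the first part of Lemma \ref{static}(e), $\kappa$ is bounded in $C^{1/4}$, so $\eta$ is bounded in $C^{2,1/4}$.

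Suppose that $\eta$ is bounded in $C^{2,\beta}$ with $0<\beta\leq\alpha$. By Lemma \ref{static}(e), $B_\pm$ is bounded in $C^{1,\beta}$ and $U$ is bounded in $C^{1-\vartheta}$. Interpolating in time with the bound on $\dt^{k-3}U$, we find that $\dt U$ is bounded in $C^\alpha$, because $(1-\vartheta)(1-\frac1{k-3})\geq\alpha$. By \eqref{eq}, $\kappa$ is bounded in $C^{1,\beta}$, and so $\eta$ is bounded in $C^{3,\beta}$.

We use this with $\beta=1/4$ and then with $\beta=\alpha$, and obtain a bound for $\eta$ in $C^{3,\alpha}$. Interpolation with $\dt^{k-2}\eta\in L^\infty$ bounds $\eta_t$ in $C^{2,\alpha}$. Schauder estimates in $\Omega_+$, which has no thin part, then bound $u_+(z)$ in $C^{2,\alpha}$. The bound for $u_-(z)$ follows from the one for $U$. This proves (iv). Finally (iii) follows from (iv), since $a_0$ is $0$-admissible and arbitrarily small in $C^2$. \qed

\section{Proof of Theorem \ref{thm:layer}}\label{sec:layer}

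We reflect the domains in the bottom and work on the cylinder $(\R/2\pi\Z)\times\R$, with $\Omega_-=\{|y|<h\}$ and $\Omega_+=\{|y|>h\}$. We take $\Phi(\sigma,\tau)=(\sigma,h_*(\sigma)+\tau)$. The bounded harmonic functions $\Psi_\pm$ take the value $Q$ on $y=h$ and $-Q$ on $y=-h$. They are odd in $y$, so the bottom is impermeable. The gradient of $\Psi_+$ decays exponentially, so the energy is finite. As $U_\pm g$ is odd, the potentials are periodic.

Bernoulli's law leads again to \eqref{eq} and \eqref{weak}, with $\kappa$ and $\V$ replaced by
$$\kappa+\mathsf g(\rho_--\rho_+)h,\qquad\V+\frac{\mathsf g}2(\rho_--\rho_+)\int_{-\pi}^\pi h^2\,d\sigma,\qquad h=h_*+\eta .$$
The added terms are smooth and of lower order. They do not affect the Fredholm property in Lemma \ref{profile}, the bootstrap arguments, or the inequalities \eqref{garding} below.

The proofs in \S\ref{sec:est} use only the following geometric facts: the two symmetries; the form of the neck; the boundedness of $\Omega_-$; and the existence of uniform boundary charts for $\Omega_+$, and for $\Omega_-$ outside the neck. All of them hold on the cylinder. So Lemmas \ref{static}--\ref{energy} remain true, and the rest of \S\ref{sec:main} applies without change. \qed

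\section{Estimates in thin domains and the proofs of Lemmas \ref{static}--\ref{energy}}\label{sec:est}

\subsection{Estimates on the Dirichlet problem}
Let $\eta$ be $\mu$-admissible and $\Omega=\Omega_-$. For $Z\in\overline\Omega$ we put $\ell(Z)=(|Z|^2+\mu)^{1/2}$. In the \emph{neck} $\{|x|<\sigma_0,\ |y|<h(x)\}$ this is comparable to $\ell(x)$.

Fix a small $c_0>0$. After dilation to unit size, the sets $\Omega\cap B(Z,c_0\ell(Z)^2)$ have uniformly $C^{1,1/2}$ boundary portions, since $H^2\subset C^{1,1/2}$. We say that a function has \emph{size $\ell^a$ in $C^{m,\beta}$ at scale $\ell^2$} if its $C^{m,\beta}$ norm on each dilated set is $O(\ell(Z)^a)$. Size at scale $\ell$ is defined in the same way. We write $\cC_a$ for the normed space of functions of size $\ell^a$ in $C^{0,1/2}$ at scale $\ell^2$. Then $\cC_a\cC_b\subset\cC_{a+b}$.

Let $P$ be the orthogonal projection of $L^2(\Omega)^2$ onto $\nabla H^1_0(\Omega)$.

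\begin{lemma}\label{thin}
The following hold uniformly in $\eta$ and $\mu$.

\textup{(a)} If $\mu>0$, then $P$ is bounded on $\cC_a$ for each $a\in\R$.

\textup{(b)} Let $\mu\geq0$ and $a\geq0$. If $|v|\leq1$ and $|\Delta v|\leq\ell^{a-4}$ in the neck, and $v=0$ on $y=\pm h$, then $|v|\leq C_a\ell^a$ in the neck.
\end{lemma}

\begin{proof}
(a) We use an exponential weight of Agmon type. Fix $Z_0\in\Omega$, and let $d$ be the distance to $Z_0$ within $\Omega$ for the metric $|dZ|/\ell^2$. As $|\nabla\ell^{-1}|\leq\ell^{-2}$, both $\ell/\ell(Z_0)$ and its inverse are at most $C(1+d)$. In this metric the neck is a strip of bounded width, with longitudinal coordinate $\int_0^x\ell^{-2}$, and the rest of $\Omega$ has bounded area. Hence, for each $c_1>0$,
$$\int_\Omega e^{-2c_1d}\ell^{2a}\,dZ\leq C\ell(Z_0)^{2a+4}.$$
Integration on vertical segments in the neck gives the Poincar\'e inequality $\|\ell^{-2}v\|_{L^2}\leq C\|\nabla v\|_{L^2}$ on $H_0^1(\Omega)$.

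Let $PF=\nabla v$, so that $\Delta v=\operatorname{div}F$. We test this equation with $e^{-2c_1d}v$. Since $|\nabla d|\leq\ell^{-2}$, for small $c_1$ we obtain
$$\|e^{-c_1d}\ell^{-2}v\|_{L^2}\leq C\|e^{-c_1d}F\|_{L^2}\leq C\ell(Z_0)^{a+2}\|F\|_{\cC_a}.$$
So the quadratic mean of $\ell^{-2}v$ on $\Omega\cap B(Z_0,2c_0\ell(Z_0)^2)$ is at most $C\ell(Z_0)^a\|F\|_{\cC_a}$. The local $C^{1,1/2}$ estimate for equations in divergence form \cite[Chapter 8]{GT} gives the claim.

(b) In the neck $|y|\leq4\ell(x)^2$. The function $\ell(x)^a(17-y^2\ell(x)^{-4})$ is therefore comparable to $\ell^a$, and its Laplacian is $-2\ell(x)^{a-4}+O(\ell^{a-2})$. A multiple of it is a barrier in the region where $\ell$ is below a constant depending on $a$. Elsewhere there is nothing to prove. When $\mu=0$, the tip can be ignored in the maximum principle because $v$ is bounded.
\end{proof}

\subsection{Proof of Lemma \ref{static}}
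We give the proof for the inner fluid. For the outer fluid it is the same with $\ell$ replaced by $1$. Indeed, near the origin $\Omega_+$ consists of the two separate pieces $\pm y>h(x)$. It has uniform boundary charts, and classical Schauder estimates replace Lemma \ref{thin}, all sources being supported in a fixed ball.

Let $\chi$ be a cut-off function supported in $(-1,1)$ and equal to $1$ near $0$. We extend a function $w(\sigma)$ to $\Omega$ by
$$w^e(\Phi(\sigma,\tau))=w(\sigma)\,\chi\Big(\frac{\eta(\sigma)-\tau}{c_0(\sin^2(\sigma/2)+\mu)}\Big)$$
in a collar of the boundary, and by zero elsewhere. The collar has width comparable to $\ell^2$, and $|\nabla w^e|\leq C(\ell^{-2}|w|+|w_\sigma|)$. Since $H^1\subset C^{0,1/2}$ and $\int\ell^{-2/5}d\sigma\leq C$, we get
\begin{equation}\label{ext}
\|(w^e,\nabla w^e)\|_{\cC_{p-2}}\leq C\|w\|_{[p]},\qquad\|\ell^{4/5}(w^e,\nabla w^e)\|_{L^2(\Omega)}\leq C\|w\|_{H^1}.
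\end{equation}

We have $\nabla\Psi=(1-P)\nabla Q^e$ and $|Q|\leq\ell^{p+1}\|\ell^{-p}g\|_{L^\infty}$. By Lemma \ref{thin}(a),
\begin{equation}\label{Psi}
\|\nabla\Psi\|_{\cC_{p-1}}\leq C\big(\|g\|_{H^1}+\|\ell^{-p}g\|_{L^\infty}\big),\qquad0\leq p\leq2 .
\end{equation}
By Hardy's inequality,
$$\|\nabla\Psi\|_{L^2}\leq\|\nabla Q^e\|_{L^2}\leq C(\|Q/\sigma\|_{L^2}+\|g\|_{L^2})\leq C\|g\|_{L^2}.$$
Conversely, $\Psi$ is odd in $y$, so $Q^2\leq h\int_0^h\Psi_y^2\,dy$ in the neck. With the usual trace inequality elsewhere, this gives
\begin{equation}\label{trace}
\|Q\|_{L^2}\leq C\|\nabla\Psi\|_{L^2(\Omega)}.
\end{equation}
This proves (b).

For small $\|w\|_{[2]}$, the map $\Theta:\Phi(\sigma,\tau)\mapsto\Phi(\sigma,\tau+w^e)$, extended by the identity, sends $\Omega$ onto the domain of $\eta+w$. It turns the Laplace equation into $\operatorname{div}(A\nabla\Psi^w)=0$. The symmetric matrix $A=\det(\nabla\Theta)\nabla\Theta^{-1}\nabla\Theta^{-T}$ is a smooth function of $(Z,w^e,\nabla w^e)$. We have
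$$\nabla\Psi^w=\big(1+P(A-1)\big)^{-1}\nabla\Psi,\qquad U_-(\eta+w)g=-z_\sigma^\perp\cdot A\nabla\Psi^w,$$
and the inner part of $K(\eta+w)[g,\tilde g]$ is $\frac12\rho_-\int A\nabla\Psi^w\cdot\nabla\tilde\Psi$. This shows the smooth dependence on $w$.

Let $A_J$ be the derivative of $A$ at $w=0$ in the directions $w_i$, $i\in J$. For $m\geq1$, $D^mU_-$ and the inner part of $D^mK$ are linear combinations of
$$z_\sigma^\perp\cdot(1-P)A_{J_1}PA_{J_2}\cdots PA_{J_l}\nabla\Psi\quad\text{and}\quad\int_\Omega\nabla\tilde\Psi\cdot A_{J_1}PA_{J_2}\cdots PA_{J_l}\nabla\Psi$$
respectively, where $J_1,\dots,J_l$ is a partition of $\{1,\dots,m\}$. Now (a) follows from \eqref{ext}, \eqref{Psi} and Lemma \ref{thin}(a).

For (c), note that $P$, and each $A_J$ whose arguments are measured in $\|\cdot\|_{[2]}$, is symmetric and bounded both on $L^2$ and on $\cC_{4/5}$. We evaluate the integral starting from its two ends. A weak velocity argument gives a field in $L^2$. A velocity argument measured in $\|\cdot\|_{[9/5]}$ gives a field in $\cC_{4/5}$. This field stays in $\cC_{4/5}$ until it meets a weak shape argument, and then it lies in $L^2$ by the second bound in \eqref{ext}. The operators left in the middle are bounded on $L^2$. If two weak shape arguments belong to the same $A_J$, we use that bound twice and the Cauchy--Schwarz inequality. This proves (c).

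For (d) we differentiate \eqref{hadamard} and use (a). The derivatives of $B_-$ are $O(\ell^{-1/5})$ when $g$ is measured in $H^1$, and $O(\ell^{-2/5})$ when one $w_i$ is measured in $H^2$. Both weights are uniformly bounded in $L^2$.

We turn to (e). By \eqref{Psi}, $U$ has size $\ell^{4/5}\leq C\ell^{1/2}$ in $C^{0,1/2}$ at scale $\ell^2$, which gives the $C^{1/4}$ bound. For the second statement it suffices to show that
\begin{equation}\label{sizeU}
U\text{ has size }\ell^{1-\vartheta}\text{ in }C^{1,\beta}\text{ at scale }\ell .
\end{equation}
Indeed $U^2$ and $gU$ then have size $\ell^{2-2\vartheta}$, and $2-2\vartheta\geq1+\beta$. Away from the origin \eqref{sizeU} is a Schauder estimate. In the neck, since $h$ and $g$ are even, $h$ and $Q$ have sizes $\ell^2$ and $\ell^{3-\vartheta}$ in $C^{2,\beta}$ at scale $\ell$. So $\phi=Q/h$ has size $\ell^{1-\vartheta}$. The function $v=\Psi-y\phi(x)$ is bounded and vanishes on $y=\pm h$. Its Laplacian $-y\phi''$ has size $\ell^{1-\vartheta}$ in $C^{0,\beta}$ at scale $\ell^2$. By Lemma \ref{thin}(b) and Schauder estimates, $v$ has size $\ell^{5-\vartheta}$ in $C^{2,\beta}$ at scale $\ell^2$. Hence the trace of $\nabla v$ has size $\ell^{2-\vartheta-\beta}$ in $C^{1,\beta}$ at scale $\ell$. As
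$$U=-\phi+hh'\phi'-v_y+h'v_x,$$
we obtain \eqref{sizeU}. \qed

\subsection{Proof of Lemma \ref{cusp}}
(a) For $U_+$ the statement is classical. For $U_-$ we may assume, by polarization, that all $w_i$ equal $w$. Set $U(\theta,\sigma)=U_-(\theta w)g$ for small $|\theta|$. By Lemma \ref{static}(a), every $\partial_\theta^jU$ is bounded. It suffices to show the same for every $\partial_\sigma^jU$, because the ellipticity of $\partial_\theta^{2j}+\partial_\sigma^{2j}$ then makes $U$ smooth in $(\theta,\sigma)$. Only a neighborhood of $\sigma=0$ matters.

There $h=h_*+\theta w$ is $x^2$ times a smooth positive function. In the variables $x$ and $\zeta=y/h$,
$$h^2\Delta=\partial_\zeta^2+x^2\mathcal R,$$
where $\mathcal R$ is a second order operator in $x\partial_x$ and $\partial_\zeta$ with smooth coefficients. We solve in powers of $x$, inverting $\partial_\zeta^2$ on $[-1,1]$ at each step. For every $J$ this yields a smooth function $\Psi^J(x,\zeta)$, equal to $\pm Q$ at $\zeta=\pm1$, such that $h^2\Delta\Psi^J$ is $x^J$ times a smooth function.

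Since $Q=O(x^3)$, also $\Psi^J=O(x^3)$. Its contribution $h'\Psi^J_x-(1+h'^2)\Psi^J_\zeta/h$ to $U$ is therefore smooth. By Lemma \ref{thin}(b) and Schauder estimates at scale $x^2$,
$$\nabla^j(\Psi-\Psi^J)=O(|x|^{J-2j}),$$
uniformly in $\theta$. As $J$ is arbitrary, (a) follows.

\medskip

(b) Let $F\in C_\sharp^\infty$. Consider the functions which are odd in $x$ and in $y$ and have gradient in $L^2(\R^2)$; if $\rho_+=0$, consider them on $\Omega_-$ only. By \eqref{trace} and the Lax--Milgram lemma, there is such a function $\Psi$ with
$$\frac12\sum_\pm\rho_\pm\int_{\Omega_\pm}\nabla\Psi\cdot\nabla\tilde\Psi=-\int_{-\pi}^\pi F'(\sigma)\,\tilde\Psi(z_*(\sigma))\,d\sigma$$
for all $\tilde\Psi$ in the same space. This is a transmission problem. Away from the origin, $\Psi$ is thus smooth up to the curve from each side. It suffices to show that its trace $Q$ is smooth near $\sigma=0$ and is $O(\sigma^2)$. Indeed, then $g=Q'\in\cD$. Moreover $\Psi$ is bounded, as it minimizes the energy for a bounded trace. So the equation reads $\rho_-U_-g-\rho_+U_+g=F'$, that is, $K(0)g=F$.

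Let $\mathcal H$ be the space of smooth functions of $X\in\R$ which, near infinity, are smooth functions of $1/X$ vanishing at $1/X=0$. We use a classical fact (see \cite{BM}): the Fourier transform maps $\mathcal H$ onto the functions which are of Schwartz class on each of the two closed half-lines, and the coefficient of $1/X$ is proportional to the jump at $0$. One direction is integration by parts. For the other, subtract a combination of the functions $(X+i)^{-j}$.

The inversion $(X,Y)=(x,y)/(x^2+y^2)$ preserves Dirichlet integrals. It sends the circular arcs \eqref{circle} and their mirror images to the lines $Y=\pm1$, and the neck into $|Y|<1$. On the upper arc, $1/X=h_*(\sigma)/\sigma$ is a smooth coordinate. Let $\psi$ be the product of $\Psi$ with a smooth radial cut-off function which vanishes on a large disc and equals $1$ near infinity. Then $\psi=0$ on $Y=0$, and
$$\Delta\psi=f\ \text{ off }Y=1,\qquad\rho_-\psi_Y(X,1^-)-\rho_+\psi_Y(X,1^+)=G(X)$$
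in the upper half-plane. Here $f$ has compact support and is smooth on each side of $Y=1$. For large $|X|$, $G$ equals $dF/dX$ up to sign, so $G\in\mathcal H\cap L^1$. Since $\psi$ has finite energy, we may take the Fourier transform in $X$. We find
\begin{multline*}
(\rho_-\xi\coth\xi+\rho_+|\xi|)\,\hat\psi(\xi,1)\\
=\hat G(\xi)-\rho_-\int_0^1\frac{\sinh\xi Y}{\sinh\xi}\hat f(\xi,Y)\,dY-\rho_+\int_1^\infty e^{-|\xi|(Y-1)}\hat f(\xi,Y)\,dY .
\end{multline*}
The right-hand side is continuous and of Schwartz class on each half-line. The multiplier on the left is continuous, is at least $\rho_-$, and is a smooth symbol on each half-line. Hence $\psi(\cdot,1)$ belongs to $\mathcal H$ and is $O(X^{-2})$, as required. \qed

\subsection{Proof of Lemma \ref{energy}}
We treat \eqref{galerkin}, and set $\eta=\bar\eta+r$. In the linear case one replaces $\eta$ by $\bar\eta$ and deletes the terms with more than one factor $r$. In this proof subscripts denote time derivatives, and $C$ depends on $k$ but not on $\eps_k\leq1$. Set
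$$e^2=\sum_{i=0}^k\nu^{2(k-i)}\big(\|r_i\|_{H^1}^2+|r_{i+1}|_\eta^2\big),$$
and let $\tilde e^2$ be the same sum over $i\leq k-1$. By Lemma \ref{static}(c) with $m=1$, the norms $|\cdot|_{\bar\eta+\theta r}$, $0\leq\theta\leq1$, are uniformly equivalent.

The forms $D^m\V$ are bounded with two arguments in $H^1$ and the others in $H^2$. The explicit expressions of $\V$ and $\kappa$, interpolation and Lemma \ref{static}(b) give, for $w$ of zero mean,
\begin{equation}\label{garding}
\begin{split}
D^2\V[w,w]&\geq C^{-1}\|w\|_{H^1}^2-C|w|_\eta^2,\\
\langle D\kappa\,w,-w_{\sigma\sigma}\rangle&\geq C^{-1}\|w\|_{H^2}^2-C\|w\|_{H^1}^2 .
\end{split}
\end{equation}

\textbullet\ \textbf{The differentiated equation.}
Let $j\leq k$. By \eqref{weak}, the quantity $\langle\dt^j(\E(\eta)-\E(\bar\eta)),v\rangle$ is a linear combination of terms of three types:
$$\text{I: }D^mK[\cdots][\,\cdot\,,v],\qquad\text{II: }D^{m+1}K[v,\cdots][\,\cdot\,,\cdot\,],\qquad\text{III: }D^{m+1}\V[v,\cdots].$$
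The dots stand for factors $\bar\eta_i$ with $i\geq1$, and for at least one factor $r_i$. Their orders $i$ add up to $j+2$ in I and II, and to $j$ in III. The forms are evaluated at $\eta$, except in the terms containing $r_0$. These come from the difference of the base points: $r_0$ is a shape argument, and the form is averaged over $\bar\eta+\theta r$. We regard all arguments of $\V$ as shape arguments.

In each term we single out one factor $r_i$ of highest order, and call it \emph{leading}. Any other factor $r_i$ has $i\leq k/2+1$, so its order stays below $k$ after one more differentiation. By the hypotheses and the definition of $e$, a factor of order $i$ obeys the following bounds, up to a constant:
$$
\begin{array}{l|c|c}
&\text{shape argument}&\text{velocity argument}\\ \hline
\text{not leading, in }\|\cdot\|_{[2]}\text{ or }\|\cdot\|_{[9/5]}&\nu^i&\nu^{i-1}\\
r_i\text{ in the weak norm}&\nu^{i-k}e\ \ (i\leq k)&\nu^{i-1-k}e\ \ (1\leq i\leq k+1)
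\end{array}
$$

\textbullet\ \textbf{Estimate on $e$.}
Take $j=k$ and $v=r_{k+1}$. Five terms must be treated separately, namely
\begin{multline*}
K[r_{k+2},v]+DK[r_{k+1}][\eta_1,v]-DK[v][r_{k+1},\eta_1]\\
-\tfrac12D^2K[v,r_k][\eta_1,\eta_1]+D^2\V[v,r_k].
\end{multline*}
The second and the third cancel. By Lemma \ref{static}(c), the other three add up to $\frac d{dt}E_0+O(\nu e^2)$, where
$$E_0=\tfrac12|r_{k+1}|_\eta^2+\tfrac12D^2\V[r_k,r_k]-\tfrac14D^2K[r_k,r_k][\eta_1,\eta_1].$$
The last term of $E_0$ is at most $C\eps_k^2\|r_k\|_{H^1}^2$ in modulus.

In each remaining term of type I, we measure $v$ and the leading factor in the weak norms. The total order is $2k+3$ and there are two velocity arguments, so the table gives $O(\nu e^2)$.

In each remaining term of type II or III, the leading factor is a shape argument of order at most $k-1$, or a velocity argument of order at most $k$. Let $T$ be the same term with $v$ replaced by $r_k$. The table gives $|T|\leq Ce\tilde e$. The original term is $\frac d{dt}T$, minus the terms in which the derivative falls on another factor or on the base point. These are all covered by the table, and they are $O(\nu e^2)$.

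Let $E=E_0+\sum T+\Lambda\tilde e^2$, each $T$ being taken with its coefficient. By \eqref{garding}, $E$ is comparable to $e^2$ if $\eps_k$ is small and $\Lambda$ is large. Since $\nu$ is nonincreasing, $\frac d{dt}\tilde e^2\leq C\nu e^2$. Therefore
$$\frac d{dt}\big(E-\langle f_k,r_k\rangle\big)\leq C\nu e^2+\|f_{k+1}\|_{L^2}\,e .$$
We integrate, use $\|f_k(t)\|_{L^2}^2\leq\int_{t_1}^t\|f_{k+1}\|_{L^2}^2$, and apply Gronwall's lemma. This yields
\begin{equation}\label{ebound}
e(t)^2\leq C\int_{t_1}^t\exp\Big(C\int_{t'}^t\nu\Big)\|f_{k+1}(t')\|_{L^2}^2\,dt' .
\end{equation}

\textbullet\ \textbf{Estimate in $H^2$.}
Let $j\leq k-1$ and take $v=-\partial_\sigma^2r_j$, which lies in the range of $\Pi_M$. By Lemma \ref{static}(b),(c), the terms of type I are at most $Ce\|v\|_{L^2}$.

For type II we use Lemma \ref{static}(d). If the leading factor is a velocity argument, its order is at most $k$, and we measure it in $H^1$. This gives $Ce\|v\|_{L^2}$ again. If it is a shape argument $r_i$ with $i<j$, we get $C\nu^{j-i}\|r_i\|_{H^2}\|v\|_{L^2}$. If it is the shape argument $r_j$, both velocity arguments have order one, and we get $C\eps_k^2\|r_j\|_{H^2}\|v\|_{L^2}$.

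In type III, the term containing $r_j$ is bounded below by the second line of \eqref{garding}. The other terms are at most $C\nu^{j-i}\|r_i\|_{H^2}\|v\|_{L^2}$ with $i<j$, because $\kappa:H^2\to L^2$ has bounded derivatives. For small $\eps_k$ we conclude that
$$\|r_j\|_{H^2}\leq C\Big(e+\|f_j\|_{L^2}+\sum_{i<j}\nu^{j-i}\|r_i\|_{H^2}\Big).$$
Since $\|f_j(t)\|_{L^2}^2\leq\int_{t_1}^t\|f_{k+1}\|^2_{L^2}$, the lemma follows from \eqref{ebound} by induction on $j$. \qed

\end{document}
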